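\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\title{Exceptional primes in the Ax--Kochen theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the finite set of primes $p$ for which Artin's conjecture on forms of
degree $d$ fails over $\QQ_p$. For every large $d$, we prove that this set
contains all the primes up to $d^{2/3}/(\log d)^4$ and has more than $d^{0.87}$
elements.
\end{abstract}

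\maketitle

\section{Introduction}

This paper deals with zeros of forms in many variables over $p$-adic fields.
Artin conjectured that a form of degree $d$ in more than $d^2$ variables over
$\QQ_p$ is isotropic, that is, has a non-trivial zero. The first counterexample
is due to Terjanian \cite{T}, and stronger ones were found in
\cite{Bk,AK,LM,Bw}.

We fix the degree $d$ and consider the set of exceptional primes
\[
\cE(d)=\bigl\{\,p \ \big|\ \text{some form of degree $d$ in $d^2+1$ variables
over $\QQ_p$ is anisotropic}\,\bigr\}.
\]
It is empty for $d\le 3$ and finite for every $d$ by the theorem of Ax and
Kochen \cite{AxK}; Brown \cite{Bn} gave an explicit, very large, upper bound.
We are interested in the opposite question: how large must $\cE(d)$ be?

The classical counterexamples have even degree divisible by $p-1$, see
Heath-Brown's survey \cite{HB}, which raises the problem of odd degrees. For a
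given $d$, they account therefore for at most $d^{o(1)}$ primes, and for none
if $d$ is odd. Li \cite{Li} recently announced an anisotropic system of three
cubic forms in $28$ variables over $\QQ_2$; by Lang's substitution argument
\cite{La}, this yields $2\in\cE(d)$ for certain odd $d$.

Our main result (Thm.\ \ref{thm_main}) requires no divisibility relation between
$p$ and $d$. It provides an anisotropic form of degree $d$ in $n\ge\max(p,3)$
variables over $\QQ_p$ as soon as
\[
d\ \ge\ C\,p\,\sqrt{P}\,(\log n)^5 .
\]
Here $C$ is an absolute constant and, for $p$ odd, $P$ is at most the largest
prime power dividing $p-1$. It follows that for all large $d$ we have
\[
\bigl\{\,p\le d^{2/3}/(\log d)^4\,\bigr\}\subset\cE(d)
\qquad\text{and}\qquad
\#\,\cE(d)>d^{0.87}
\]
(Cor.\ \ref{cor_all} and \ref{cor_many}). These are lower bounds only. We do not
determine the order of magnitude of $\#\,\cE(d)$, and we do not decide whether
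$\cE(d)$ can contain a prime larger than $d$.

Following Arkhipov and Karatsuba \cite{AK}, we use power sums and $p$-adic
interpolation in the exponent. When $p-1$ does not divide the exponent, a power
sum may cancel because of the roots of unity of $\ZZ_p$. We treat the primary
components of this finite group one at a time, and we prevent the cancellation by
weights adapted from an argument of Boyd \cite{Bo} on polynomials with
coefficients $\pm1$. This leads to non-zero cyclotomic integers whose $p$-adic
valuations have to be bounded. Bounding each valuation by that of the norm would
reach all primes only up to about $d^{1/2}$. We go further by averaging over the
characters of the group (Lemma \ref{lem_average}).

Throughout, $v$ is the $p$-adic valuation, and a vector of $\ZZ_p^n$ is
\emph{primitive} if one of its coordinates is a unit. All implied constants are
absolute.

\section{Truncated monomials and forms}

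It is convenient to work first with functions whose degree is an arbitrary
integer. For $y\in\ZZ_p$ and $a\in\ZZ$, we put
\[
y^{[a]}=y^a \quad\text{if } y\in\ZZ_p^\times,
\qquad
y^{[a]}=0 \quad\text{if } y\in p\ZZ_p .
\]
In particular $y^{[0]}$ is the indicator function of the units. For $T\ge1$ and
$w\in\ZZ$, we denote by $W(T,w)$ the $\ZZ_p$-module of functions
$\ZZ_p^n\to\ZZ_p$ generated by the \emph{truncated monomials}
\[
\prod_{i\in S}x_i^{[a_i]},
\qquad S\subset\{1,\dots,n\},\quad 1\le\#S\le T,\quad \sum_{i\in S}a_i=w .
\]
Since $y^{[a]}y^{[b]}=y^{[a+b]}$, we have
\begin{equation}\label{eq_product}
W(T,w)\cdot W(T',w')\subset W(T+T',w+w').
\end{equation}

The next statement replaces such a function by a form. It is close to the
modulus amplification used in circuit complexity \cite{BT}. What matters for us
is that $T$ and the precision $M$ contribute additively to the degree.

\begin{lemma}\label{lem_form}
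Let $T,M\ge1$ and $d\ge(p+1)(T+M)$ be integers. For each $\Phi\in W(T,d)$, there
exists a form $F\in\ZZ_p[X_1,\dots,X_n]$ of degree $d$ such that
$F(x)\equiv\Phi(x)\pmod{p^M}$ for all $x\in\ZZ_p^n$.
\end{lemma}

\begin{proof}
We start with one variable. The Chinese remainder theorem gives
\[
\ZZ_p[Y]/(Y^p-Y)^M\ \cong\ \ZZ_p[Y]/(Y^M)\times\ZZ_p[Y]/(Y^{p-1}-1)^M ,
\]
and $Y$ is invertible in the second factor. For $a\in\ZZ$, let $Q_a$ be the
polynomial of degree $<pM$ which represents $(0,Y^a)$. Evaluation at $y\in\ZZ_p$
modulo $p^M$ factors through the first factor if $y\in p\ZZ_p$, and through the
second one if $y$ is a unit. Thus $Q_a(y)\equiv y^{[a]}\pmod{p^M}$ for all
$y\in\ZZ_p$. By Euclidean division, we write
\begin{equation}\label{eq_expand}
Q_a=\sum_{k=0}^{M-1}Q_{a,k}(Y)\,(Y^p-Y)^k,
\qquad Q_{a,k}\in\ZZ_p[Y],\quad \deg Q_{a,k}\le p-1 .
\end{equation}

By linearity, we can assume that $\Phi=\prod_{i\in S}x_i^{[a_i]}$. We pick
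$j\in S$ and put $S'=S\setminus\{j\}$. We expand $\prod_{i\in S'}Q_{a_i}(Y_i)$ by
means of \eqref{eq_expand}. Since $y^p-y\in p\ZZ_p$ for all $y\in\ZZ_p$, the term
of index $(k_i)$ takes its values in $p^M\ZZ_p$ when $\sum k_i\ge M$. Discarding
these terms, we obtain a polynomial $Q$ with coefficients in $\ZZ_p$ such that
\[
Q(y)\equiv\prod_{i\in S'}y_i^{[a_i]}\pmod{p^M}
\qquad\text{for all } y\in\ZZ_p^{S'},
\]
and
\[
\deg Q\le(p-1)(T-1)+p(M-1)\le d-M .
\]
It follows that $F=X_j^d\,Q\bigl((X_i/X_j)_{i\in S'}\bigr)$ is a form of degree
$d$ which is divisible by $X_j^M$ in $\ZZ_p[X_1,\dots,X_n]$. If $x_j\in p\ZZ_p$,
we have $F(x)\equiv0=\Phi(x)$ modulo $p^M$. If $x_j$ is a unit, we have
\[
F(x)\equiv x_j^d\prod_{i\in S'}(x_i/x_j)^{[a_i]}=\Phi(x)\pmod{p^M},
\]
because $\sum_{i\in S}a_i=d$.
\end{proof}

To pass from a family of functions to a single one, we use the standard
anisotropic forms.

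\begin{lemma}\label{lem_normic}
For each $\delta\ge1$, there exists a form $N_\delta$ of degree $\delta$ in
$\delta^2$ variables over $\ZZ_p$ such that
\[
v\bigl(N_\delta(y)\bigr)<\delta\,\bigl(1+\min_i v(y_i)\bigr)
\]
for every non-zero $y\in\ZZ_p^{\delta^2}$.
\end{lemma}

\begin{proof}
Let $\mathrm{Nm}$ be the norm form of the unramified extension of degree $\delta$
of $\QQ_p$, written in an integral basis. It satisfies
$v(\mathrm{Nm}(z))=\delta\min_i v(z_i)$. We split $y$ into blocks
$y^{(0)},\dots,y^{(\delta-1)}$ of $\delta$ variables and put
$N_\delta(y)=\sum_k p^k\,\mathrm{Nm}(y^{(k)})$. The valuations of the non-zero
terms are distinct modulo $\delta$, so that $v(N_\delta(y))$ is the least of
them.
\end{proof}

\section{Weighted sums of roots of unity}

From now on, we count $1$ among the prime powers. Boyd \cite{Bo} bounded the
order of vanishing at $1$ of a polynomial with coefficients $\pm1$ by using a
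small prime which does not divide its length. The following lemma is a variant
of his argument.

\begin{lemma}\label{lem_weights}
Let $n\ge2$, let $\ell$ be a prime and let $k_\ell$ be the least integer such
that $\ell^{k_\ell}>n$. There exists an integer-valued polynomial
\[
c_\ell(r)=\sum_{0\le j<\ell k_\ell}\beta_j\binom rj,
\qquad \beta_j\in\ZZ,\quad|\beta_j|\le2^j,
\]
with the following property. For each integer $1\le N\le n$ prime to $\ell$, each
prime power $m$ and all $m$-th roots of unity $\zeta_0,\dots,\zeta_{N-1}$ in a
field of characteristic zero, we have
\[
\sum_{r=0}^{N-1}c_\ell(r)\,\zeta_r\ne0 .
\]
\end{lemma}

\begin{proof}
We define $\varphi:\ZZ\to\{0,\pm1\}$ by $\varphi(r)=1$ if $r\equiv0\pmod\ell$,
$\varphi(r)=-1$ if $r\equiv-1\pmod\ell$, and $\varphi(r)=0$ otherwise. Let $E$ be
the shift operator $(E\psi)(r)=\psi(r+1)$ and let $\Delta=E-1$. We put
$\beta_j=(\Delta^j\varphi)(0)$ for all $j\ge0$. Then $|\beta_j|\le2^j$, and
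Newton's formula reads $\varphi(r)=\sum_{j\ge0}\beta_j\binom rj$ for $r\ge0$.

We have $\Delta^\ell\equiv E^\ell-1$ modulo $\ell\,\ZZ[E]$. Hence $\Delta^\ell$
maps an $\ell$-periodic function $\ZZ\to\ZZ$ to $\ell$ times such a function. It
follows that $\ell^{k_\ell}$ divides $\beta_j$ for $j\ge\ell k_\ell$, so that
\begin{equation}\label{eq_congruence}
c_\ell(r)\equiv\varphi(r)\pmod{\ell^{k_\ell}}\qquad\text{for all } r\ge0 .
\end{equation}

Let $\zeta$ be a primitive $m$-th root of unity and consider
$\sigma=\sum_{r=0}^{N-1}\varphi(r)\zeta_r\in\ZZ[\zeta]$. Since $\ell\nmid N$, we
have
\[
\sum_{r=0}^{N-1}\varphi(r)=\lceil N/\ell\rceil-\lfloor N/\ell\rfloor=1,
\]
whence $\sigma\equiv1$ modulo $1-\zeta$. As $m$ is a prime power, $1-\zeta$ is
not a unit of $\ZZ[\zeta]$. Thus $\sigma\ne0$.

On the other hand, all complex conjugates of $\sigma$ have absolute value at most
$N<\ell^{k_\ell}$. The norm of $\sigma/\ell^{k_\ell}$ is then non-zero and of
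absolute value $<1$, so that $\sigma\notin\ell^{k_\ell}\ZZ[\zeta]$. We conclude
by \eqref{eq_congruence}.
\end{proof}

One such sum may have a $p$-adic valuation of the size of $m$. This cannot happen
for many characters at the same time.

\begin{lemma}\label{lem_average}
Let $m\ge1$ and let $\zeta_0,\dots,\zeta_{N-1}\in\ZZ_p$ be $m$-th roots of unity.
Let $c_0,\dots,c_{N-1}$ be integers with $\sum|c_r|\le H$, where $H\ge2$. We
assume that
\[
S(b)=\sum_r c_r\,\zeta_r^{\,b}
\]
is non-zero for each $b\in\ZZ/m\ZZ$. Then for each $e\in\ZZ/m\ZZ$, there exists
$b\in\ZZ/m\ZZ$ such that
\[
v\bigl(S(b)\bigr)\le2\log_pH
\qquad\text{and}\qquad
v\bigl(S(e-b)\bigr)\le2\log_pH .
\]
\end{lemma}

\begin{proof}
An automorphism of the cyclotomic field generated by the $\zeta_r$ raises them
all to the same power prime to $m$, so it permutes the factors of $\prod_bS(b)$.
This product is therefore a non-zero rational integer, of absolute value at most
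$H^m$. We get
\[
\sum_{b\in\ZZ/m\ZZ}v\bigl(S(b)\bigr)\le m\log_pH .
\]
All terms are non-negative, so that the set $B$ of those $b$ satisfying
$v(S(b))>2\log_pH$ has fewer than $m/2$ elements. Any $b$ outside $B\cup(e-B)$ is
suitable.
\end{proof}

\section{Weighted power sums}

\subsection{Setting}\label{subsec_setting}
We put $h=p-1$ if $p$ is odd and $h=2$ if $p=2$. Each unit $y\in\ZZ_p^\times$ is
uniquely a product $y=\omega(y)\langle y\rangle$, where $\omega(y)^h=1$ and
$\langle y\rangle\in1+2p\ZZ_p$.

We fix $n\ge\max(p,3)$ and put $L=\log n$. By Chebyshev's estimate, there is an
absolute constant $C_0$ such that the product of the primes $\ell\le C_0L$
exceeds $n$. We denote by $\cL$ the set of these primes. Each integer
$1\le N\le n$ is then prime to some $\ell\in\cL$. With the notation of Lemma
\ref{lem_weights}, we put
\[
t=\max_{\ell\in\cL}\ \ell k_\ell,
\qquad H=(2n)^{t+1},
\qquad A=\lceil2\log_pH\rceil .
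\]
Since $p\le n$, we have
\begin{equation}\label{eq_sizes}
\#\cL=O(L),\qquad t=O(L^2),\qquad A=O(L^3/\log p).
\end{equation}
For $\ell\in\cL$ and $0\le r<n$, we have
$|c_\ell(r)|\le\sum_{j<t}(2n)^j\le(2n)^t$, whence
\begin{equation}\label{eq_height}
\sum_{r=0}^{n-1}|c_\ell(r)|\le H .
\end{equation}

For $x\in\ZZ_p^n$, we denote by $r_i(x)$ the number of units among
$x_1,\dots,x_{i-1}$. For $\ell\in\cL$ and $a\in\ZZ$, we define the weighted power
sum
\[
G_{\ell,a}(x)=\sum_{i=1}^n c_\ell\bigl(r_i(x)\bigr)\,x_i^{[a]} .
\]
The integer $\binom{r_i(x)}j$ is the $j$-th elementary symmetric function of
$x_1^{[0]},\dots,x_{i-1}^{[0]}$. Only indices $j<t$ occur in $c_\ell$, so that
\begin{equation}\label{eq_G}
G_{\ell,a}\in W(t,a).
\end{equation}

\subsection{A family without common zero}

\begin{proposition}\label{prop_family}
Let $m$ be a prime power dividing $h$, let $u=h/m$ and let $w\in u\ZZ$. We
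consider the functions
\[
\Phi^{w}_{\ell,b,j}=G_{\ell,\,ub+hj}\cdot G_{\ell,\,w-ub-hj}
\qquad(\ell\in\cL,\quad0\le b<m,\quad0\le j\le12A).
\]

\noindent{\rm(1)} They belong to $W(2t,w)$.

\smallskip

\noindent{\rm(2)} For each primitive $x\in\ZZ_p^n$, one of them satisfies
$v\bigl(\Phi^{w}_{\ell,b,j}(x)\bigr)\le18A$.
\end{proposition}

\begin{proof}
(1) This follows from \eqref{eq_product} and \eqref{eq_G}.

\smallskip

\noindent(2) Let $y_0,\dots,y_{N-1}$ be the unit coordinates of $x$, listed in
their order of appearance. We have $1\le N\le n$ and we choose $\ell\in\cL$ prime
to $N$. Writing $c_r=c_\ell(r)$, we have
\[
G_{\ell,a}(x)=\sum_{r=0}^{N-1}c_r\,y_r^{\,a}\qquad(a\in\ZZ).
\]

\noindent\emph{Choice of $b$.} The elements $\zeta_r=\omega(y_r)^u$ are $m$-th
roots of unity. Lemma \ref{lem_weights}, applied to the $\zeta_r^{\,b}$, shows
that $S(b)=\sum_rc_r\zeta_r^{\,b}$ is non-zero for every $b$. In view of
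\eqref{eq_height}, Lemma \ref{lem_average} applies with $e=w/u$. It provides
$0\le b<m$ such that the two integers $a_1=ub$ and $a_2=w-ub$ satisfy
\begin{equation}\label{eq_good}
v\Bigl(\sum_rc_r\,\omega(y_r)^{a_i}\Bigr)\le A\qquad(i=1,2).
\end{equation}

\noindent\emph{Choice of $j$.} We use the ring of power series $\cR$ and its
Gauss valuation $\gamma$, see the appendix. According to Lemma
\ref{lem_series}.(1), the series
\[
f_i(Z)=\sum_rc_r\,y_r^{\,a_i}\,\langle y_r\rangle^Z\qquad(i=1,2)
\]
belong to $\cR$. The value $f_i(-a_i)$ is the sum occurring in \eqref{eq_good},
so that $\gamma(f_i)\le A$. Since $\omega(y_r)^h=1$, we have also
\[
f_i(hj)=G_{\ell,\,a_i+hj}(x)\qquad(j\in\ZZ).
\]
We put $f(Z)=f_1(hZ)\,f_2(-hZ)$. Then $f(j)=\Phi^w_{\ell,b,j}(x)$ for
$0\le j\le 12A$. As $v(h)\le1$ and $\gamma$ is additive on products, Lemma
\ref{lem_series}.(2) shows that $f\in\cR$ and $\gamma(f)\le6A$. Lemma
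\ref{lem_series}.(3) provides an integer $0\le j\le12A$ such that
$v(f(j))\le18A$.
\end{proof}

\section{Anisotropic forms}

We keep the setting of \S\ref{subsec_setting}. Substituting the above family in
$N_\delta$ multiplies the degree by $\delta$. Since negative degrees are allowed,
this factor can be removed.

\begin{proposition}\label{prop_single}
Let $m$ be a prime power dividing $h$ and let $w\in(h/m)\ZZ$. There exist
positive integers
\[
T_m=O\bigl(\sqrt m\,L^4\bigr),
\qquad
M_m=O\bigl(\sqrt m\,L^5/\log p\bigr)
\]
and a function $\Psi\in W(T_m,w)$ such that $v(\Psi(x))<M_m$ for every primitive
$x\in\ZZ_p^n$.
\end{proposition}

\begin{proof}
We consider the two families $\Phi^{w}$ and $\Phi^{-w}$ of Proposition
\ref{prop_family}. Each one has $s=\#\cL\cdot m\,(12A+1)$ members, and
$s=O(mL^4)$ by \eqref{eq_sizes}. We put
$\delta=\lceil\sqrt s\,\rceil=O(\sqrt m\,L^2)$. Completing the families by zeros,
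we can substitute them in the forms of Lemma \ref{lem_normic} and define
\[
\Psi=N_{\delta+1}\bigl(\Phi^{w}\bigr)\cdot N_{\delta}\bigl(\Phi^{-w}\bigr).
\]
We have $(\delta+1)w-\delta w=w$. According to \eqref{eq_product}, $\Psi$ belongs
to $W(T_m,w)$ with $T_m=2t(2\delta+1)$. For $x$ primitive, Proposition
\ref{prop_family}.(2) and Lemma \ref{lem_normic} show that
\[
v\bigl(\Psi(x)\bigr)<M_m:=(2\delta+1)(18A+1).
\]
The estimates on $T_m$ and $M_m$ follow from \eqref{eq_sizes}.
\end{proof}

We write $h$ as a product of powers of distinct primes and call them the
\emph{primary factors} of $h$. Given $d\ge1$, we denote by $P(p,d)$ the largest
primary factor of $h$ which does not divide $d$; if $h$ divides $d$, we put
$P(p,d)=1$. In all cases $P(p,d)\le p$.

\begin{theorem}\label{thm_main}
There exists an absolute constant $C$ with the following property. Let $p$ be a
prime and let $n\ge\max(p,3)$ and $d\ge1$ be integers such that
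\[
d\ \ge\ C\,p\,\sqrt{P(p,d)}\,(\log n)^5 .
\]
Then there exists an anisotropic form of degree $d$ in $n$ variables over
$\QQ_p$.
\end{theorem}

\begin{proof}
We put $P=P(p,d)$. Let $\cM$ be the set of primary factors of $h$ which do not
divide $d$; if there is none, we take $\cM=\{1\}$. We have $\#\cM\le\log_2p$.

The g.c.d.\ of the integers $h/m$ for $m\in\cM$ is the product of the primary
factors of $h$ which divide $d$, so it divides $d$. We can write then
\[
d=\sum_{m\in\cM}w_m\qquad\text{with } w_m\in(h/m)\ZZ .
\]
For each $m\in\cM$, Proposition \ref{prop_single} provides a function
$\Psi_m\in W(T_m,w_m)$. We put
\[
\Psi=\prod_{m\in\cM}\Psi_m,\qquad T=\sum_{m\in\cM}T_m,\qquad M=\sum_{m\in\cM}M_m .
\]
Then $\Psi\in W(T,d)$, and $v(\Psi(x))<M$ for every primitive $x$. Since
$\log p\le L$, we have
\[
T+M=O\Bigl(\log p\cdot\sqrt P\,\bigl(L^4+L^5/\log p\bigr)\Bigr)
=O\bigl(\sqrt P\,L^5\bigr).
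\]
For a suitable absolute constant $C$, our assumption implies therefore that
$d\ge(p+1)(T+M)$. Lemma \ref{lem_form} provides a form $F$ of degree $d$ which is
congruent to $\Psi$ modulo $p^M$ on $\ZZ_p^n$. It satisfies
\begin{equation}\label{eq_final}
F(x)\not\equiv0\pmod{p^M}\qquad\text{for every primitive } x\in\ZZ_p^n .
\end{equation}
Each non-zero vector of $\QQ_p^n$ is proportional to a primitive one. Thus $F$ is
anisotropic.
\end{proof}

\begin{remarks}
(a) Property \eqref{eq_final} depends only on the coefficients of $F$ modulo
$p^M$. A congruence class of integral forms is Zariski dense, so we can choose $F$
non-singular with coefficients in $\ZZ$. By the Chinese remainder theorem, a
single such form serves for all the primes $p$ to which the theorem applies for
the given $n$ and $d$.

\smallskip

\noindent(b) Lemma \ref{lem_form} requires $d>p$. The method says nothing about
primes $p\ge d$.
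\end{remarks}

\section{The set of exceptional primes}

\subsection{An interval of exceptional primes}

\begin{corollary}\label{cor_all}
{\rm(1)} For $d$ large enough, $\cE(d)$ contains every prime
$p\le d^{2/3}/(\log d)^4$.

\smallskip

\noindent{\rm(2)} Let $0<\varepsilon<2/3$. For $d$ large enough in terms of
$\varepsilon$ and for every prime $p\le d^{2/3-\varepsilon}$, there exists an
anisotropic form of degree $d$ in $\lfloor\exp(d^{\varepsilon/4})\rfloor$
variables over $\QQ_p$.
\end{corollary}

\begin{proof}
We apply Theorem \ref{thm_main} with the bound $P(p,d)\le p$.

\smallskip

\noindent(1) For $n=d^2+1$, we have $p^{3/2}(\log n)^5=O(d/\log d)$.

\smallskip

\noindent(2) For $n=\lfloor\exp(d^{\varepsilon/4})\rfloor$ and $d$ large, we have
$n\ge\max(p,3)$ and $p^{3/2}(\log n)^5\le d^{1-\varepsilon/4}$.
\end{proof}

\subsection{Primes $p$ such that $p-1$ is smooth}
We use the following theorem of Baker and Harman \cite[Thm.\ 1]{BH}. There is a
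constant $C_1$ such that, for all large $X$, there are more than
$X/(\log X)^{C_1}$ primes $p\le X$ for which $p-1$ has no prime factor exceeding
$X^{0.2961}$.

\begin{corollary}\label{cor_many}
For $d$ large enough, we have $\#\,\cE(d)>d^{0.87}$. In particular $\cE(d)$
contains a prime larger than $d^{0.87}$.
\end{corollary}

\begin{proof}
We put $X=d^{0.871}$ and $Y=X^{0.2961}$. There are $O(\sqrt z)$ prime powers
$\ell^a\le z$ with $a\ge2$. By dyadic summation, the reciprocals of those
exceeding $Y$ have sum $O(Y^{-1/2})$. Hence only $O(XY^{-1/2})$ positive integers
up to $X$ are divisible by one of them. Combined with the theorem of Baker and
Harman, this shows that for $d$ large, at least
\[
X/(\log X)^{C_1}-O\bigl(XY^{-1/2}\bigr)>d^{0.87}
\]
primes $p\le X$ satisfy $P(p,d)\le Y$. For such a prime, we have
\[
p\,\sqrt{P(p,d)}\le X^{1.14805}\le d^{\,0.99996}.
\]
Theorem \ref{thm_main} applies then with $n=d^2+1$ once $d$ is large enough.
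\end{proof}

\appendix

\section{Values of $p$-adic power series}

We collect here the standard facts used in Proposition \ref{prop_family}. Let
$\cR$ be the ring of power series $f=\sum_kb_kZ^k\in\ZZ_p[[Z]]$ such that
$v(b_k)\ge k/2$ for all $k$. They converge on $\ZZ_p$. For $f\ne0$, we put
$\gamma(f)=\min_kv(b_k)$. We have $\gamma(f)\le v(f(z))$ for all $z\in\ZZ_p$.
Since $\mathbb F_p[[Z]]$ is a domain, we have also
$\gamma(fg)=\gamma(f)+\gamma(g)$.

\begin{lemma}\label{lem_series}
{\rm(1)} For $y\in1+2p\ZZ_p$, the series $y^Z=\exp(Z\log y)$ belongs to $\cR$.

\smallskip

\noindent{\rm(2)} Let $f\in\cR$ be non-zero and let $\lambda\in\ZZ_p$ with
$v(\lambda)\le1$. Then $f(\lambda Z)\in\cR$ and
$\gamma\bigl(f(\lambda Z)\bigr)\le3\gamma(f)$.

\smallskip

\noindent{\rm(3)} Let $f\in\cR$ be non-zero. There exists an integer
$0\le j\le2\gamma(f)$ such that $v(f(j))\le3\gamma(f)$.
\end{lemma}

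\begin{proof}
(1) The coefficient $(\log y)^k/k!$ has valuation at least
$k\bigl(v(2p)-\frac1{p-1}\bigr)\ge k/2$.

\smallskip

For the two other assertions, let $k$ be the largest index such that
$v(b_k)=\gamma(f)$. By definition of $\cR$, we have $k\le2\gamma(f)$.

\smallskip

\noindent(2) The series $f(\lambda Z)$ clearly belongs to $\cR$, and its
coefficient $b_k\lambda^k$ has valuation at most $\gamma(f)+k\le3\gamma(f)$.

\smallskip

\noindent(3) We have
\[
\sum_{j=0}^k(-1)^{k-j}\binom kjf(j)=k!\sum_{i\ge k}\sigma(i,k)\,b_i ,
\]
where the $\sigma(i,k)$ are the Stirling numbers of the second kind. They are
integers and $\sigma(k,k)=1$. By the choice of $k$, the right-hand side has
valuation $v(k!)+\gamma(f)\le k+\gamma(f)\le3\gamma(f)$. Thus one of
$f(0),\dots,f(k)$ has valuation at most $3\gamma(f)$.
\end{proof}

\end{document}
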